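# Sharp asymptotics of the number of rational points near a curved manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 Rational points near manifolds

In Diophantine approximation one distinguishes between the rational points that lie *on* a manifold and those that lie *near* it. The number of the former depends on fine arithmetic properties. The number of the latter should be given by a volume, as soon as the manifold is curved and the neighbourhood is not too thin. This raises two questions: how much curvature is needed, and how thin can the neighbourhood be?

We fix a dimension $d\ge1$ and a codimension $m\ge1$, and we set $n:=d+m$. Let $I_0\subset\mathbb R^d$ be a half-open cube, let $f\in C^2(\overline{I_0},\mathbb R^m)$, and let $\|\cdot\|_*$ be a norm on $\mathbb R^m$ whose unit ball has volume $v_*$. For $Q\ge1$ and $0<\delta\le1$ we define
$$N(Q,\delta):=\#\{(q,a,b)\in\mathbb Z\times\mathbb Z^d\times\mathbb Z^m\,;\ 0<q\le Q,\ a/q\in I_0,\ \|qf(a/q)-b\|_*<\delta\}.$$
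The same conditions define a subset of $\mathbb R^{n+1}$ of volume
$$V(Q,\delta):=\frac{v_*|I_0|}{d+1}\,\delta^mQ^{d+1}.$$
The map $f$ is called *$l$-nondegenerate* if its partial derivatives of orders $2,\dots,l$ span $\mathbb R^m$ at every point of $\overline{I_0}$. A central conjecture of the subject, due to Huang [14, 15], takes the following form for a graph.

**Conjecture.** *If $f$ is $l$-nondegenerate with $l\le m+1$, then for every $\varepsilon>0$*
$$N(Q,\delta)\sim V(Q,\delta)\quad\text{as }Q\to\infty\text{ with }\delta\ge Q^{-1/m+\varepsilon}.\tag{1.1}$$

We prove (1.1) for $l=2$, in every dimension and every codimension. This settles the conjecture for hypersurfaces. It also settles the only value of $l$ for which the conjecture can hold in general, since simple examples contradict it for $l\ge3$.

### 1.2 History

For planar curves, upper bounds were obtained by Huxley [16] and by Vaughan and Velani [26], lower bounds by Beresnevich, Dickinson and Velani [2], and the equivalence (1.1) by Huang [13]. Beresnevich [1] proved the lower bound $N\gtrsim V$ for analytic nondegenerate manifolds when $\delta^mQ$ is large.

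For $d\ge2$, the upper bounds and equivalents known to us fall into two groups.

1. *The full range of $\delta$, under strong curvature.* Huang [14] proved (1.1) for sufficiently smooth hypersurfaces of non-vanishing Gaussian curvature. Schindler and Yamagishi [21] treated higher codimension when every nonzero combination of the Hessians of the components of $f$ is invertible. This forces $m$ to be at most the Radon–Hurwitz number of $d$. Munkelt [19] allowed a small corank, and Srivastava and Technau [25] allowed certain isolated flat points.
2. *Weak curvature, in a shorter range of $\delta$.* This includes the results of [4, 22] under rank conditions. It also includes those of Beresnevich and Yang [5] and of Schindler, Srivastava and Technau [20], which cover all nondegenerate manifolds.

Even when the Gaussian curvature does not vanish, the error terms in [14] exceed $Q^d$ by an unbounded factor, so the scale $\delta\approx1/Q$ is not reached. At that scale, Smith [23] obtained lower bounds from Ratner's theorems.

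### 1.3 Main results and layout

We measure the curvature by the integer
$$\rho:=\min\{\operatorname{rank}\,d^2(\theta\cdot f)(x)\,;\ x\in\overline{I_0},\ \theta\in\mathbb R^m\setminus\{0\}\},$$
so that $f$ is 2-nondegenerate exactly when $\rho\ge1$. We set
$$\rho_*:=\max\{\rho,2\},\qquad \kappa:=\frac{\rho_*}{2m+\rho_*-2},\qquad\lambda:=\frac2{1+\kappa}.\tag{1.2}$$
Note that $1/m\le\kappa\le1$.

**Theorem 1.1.** *Let $f$ be $C^2$ and 2-nondegenerate. For every $\varepsilon>0$ there is a constant $C$ such that, whenever $Q^{-\kappa}\le\delta\le1$,*
$$\left|\frac{N(Q,\delta)}{V(Q,\delta)}-1\right|\le C\,Q^\varepsilon\,(\delta Q^\kappa)^{-\frac1{1+\kappa}}.$$
*In particular (1.1) holds.*

For a hypersurface, the only hypothesis is that at each point *one* principal curvature is nonzero. In the special case $\rho=d$, $m\ge2$, we recover the range of [21] with only two derivatives. Longer ranges are known in that case [24, 12].

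The next result removes the loss $Q^\varepsilon$ from Huang's theorem in all the cases where this is possible.

**Theorem 1.2.** *Let $m=1$ and let $f$ be $C^2$. Assume that $d\ge3$ and $\det d^2f\ne0$ on $\overline{I_0}$, or that $d=2$ and $\det d^2f>0$ on $\overline{I_0}$. Then, whenever $Q^{-1}\le\delta\le1$,*
$$\left|\frac{N(Q,\delta)}{V(Q,\delta)}-1\right|\le C\,(\delta Q)^{-1/2}.$$
*In particular $N\sim V$ as soon as $\delta Q\to\infty$.*

Let $\mathcal S(\tau)$ be the set of $y\in\mathbb R^n$ such that $qy$ lies within $q^{-\tau}$ of $\mathbb Z^n$, in the sup norm, for infinitely many $q\in\mathbb N$.

**Corollary 1.3.** *Let $f$ be $C^2$, let $\mathcal M$ be its graph over the interior of $I_0$, and let $\varepsilon>0$.*

1. *If $f$ is 2-nondegenerate, then $N(Q,\delta)\le C(\delta^mQ^{d+1}+Q^{d+\varepsilon})$ for all $Q$ and $\delta$. Under the hypotheses of Theorem 1.2 one may take $\varepsilon=0$.*
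2. *If $d^2f$ vanishes nowhere on $\overline{I_0}$, then $\mathcal M$ contains $O(Q^{d+\varepsilon})$ rational points of denominator at most $Q$.*
3. *If $f$ is 2-nondegenerate and $1/n\le\tau<1/m$, then $\mathcal M\cap\mathcal S(\tau)$ has Hausdorff dimension $\frac{n+1}{\tau+1}-m$.*

The following examples show that the two theorems are sharp.

**Proposition 1.4.**

1. *For each $m$ there is a 2-nondegenerate $f$ such that $N/V\to\infty$ when $\delta=o(Q^{-1/m})$.*
2. *For each $m\ge2$ there is a 3-nondegenerate $f$ for which (1.1) fails.*
3. *The conclusion of Theorem 1.2 fails for $f(x)=x^2$ and for $f(x)=x_1x_2$.*

We claim no novelty for these examples. To our knowledge, the failure of (1.1) for space curves was pointed out by Chen, Seeger, Srivastava and Technau [8].

Our approach has a parallel in Mirebeau's thesis on anisotropic finite elements [18]. There, the behaviour of a small cell is read from a *shape function*, defined by an extremal problem for the Taylor polynomial of $f$. In Chapter 8 of [18], which is joint work with Cohen [9], the degeneracy of the cells is followed along a tree of refinements. For quadratic $f$, a fixed number of refinements contracts its average, up to an additive constant. This inequality survives a small perturbation of the Hessian, and can therefore be iterated for a $C^2$ function.

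We apply a similar scheme to the thin boxes that cover the cone over $\mathcal M$, with degeneracy now measured relative to the integer lattice. Such boxes and their lattices were used by Elkies [10] and in [1, 5]. The measure of degeneracy, and the way sublattices of different ranks are combined in §3.3, are due to Eskin, Margulis and Mozes [11]. Their work on the Oppenheim conjecture treats quadrics and has the same two exceptional signatures as Theorem 1.2. Related inequalities for expanding curves appear in [17].

The shape function is defined and estimated in §2. In §3 we pass from quadratic maps to $C^2$ maps and bound the average degeneracy of the cells. The results above are proved in §4.

### Notations

We set $D:=n+1$ and write the elements of $\mathbb R^D$ as $\xi=(c,p,\theta)\in\mathbb R\times\mathbb R^d\times\mathbb R^m$. The symbol $|\cdot|$ denotes Lebesgue measure, and also the Euclidean norm on $\mathbb R^D$ and on $\bigwedge^j\mathbb R^D$. A linear map and its exterior powers are denoted by the same letter. We write $X\lesssim Y$ for $X\le CY$.

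## 2. The shape function

For $g\in C^1([0,1]^d,\mathbb R^m)$, $z\in[0,1]^d$ and an integer $L\ge2$, we define two linear maps of $\mathbb R^D$:
$$U_g(z)\xi:=\big(c+p\cdot z+\theta\cdot g(z),\ p+\nabla(\theta\cdot g)(z),\ \theta\big),\qquad A_L\xi:=(c,\,p/L,\,\theta/L^2).$$
Let $\pi:\mathbb R^d\to\mathbb R^m$ be a homogeneous quadratic map. We attach to $\xi$ the polynomial
$$\varphi_\xi(z):=c+p\cdot z+\theta\cdot\pi(z).$$
Then $U_\pi(z)\xi=(\varphi_\xi(z),\nabla\varphi_\xi(z),\theta)$ is defined for all $z\in\mathbb R^d$, and
$$U_\pi(z+z')=U_\pi(z)U_\pi(z'),\qquad A_LU_\pi(z)A_L^{-1}=U_\pi(Lz).\tag{2.1}$$
For $1\le j\le n$, the *shape function* is
$$K_j(\pi,L):=\sup_w\int_{[0,1]^d}\frac{dz}{|A_LU_\pi(z)w|},\tag{2.2}$$
where $w$ ranges over the decomposable unit vectors of $\bigwedge^j\mathbb R^D$. It measures how much the inverse covolume of a sublattice of rank $j$ can grow, on average, when a cell is divided into $L^d$ parts.

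In this section $\pi$ ranges over a compact set $\mathcal P$. The implicit constants may depend on $\mathcal P$, but not on $L$ or $w$.

We begin with a sublevel estimate. A polynomial $\varphi$ of degree at most two can be written $\varphi(z)=Z^{\mathrm T}SZ$, with $Z=(1,z)$ and $S$ symmetric. We denote by $s_1(\varphi)\ge s_2(\varphi)$ the two largest singular values of $S$.

**Lemma 2.1.** *Assume that $c_0\le s_1(\varphi)\le1/c_0$. For $0<h\le1$, and with constants depending on $c_0$ and $d$,*
$$|\{z\in[0,1]^d\,;\ |\varphi(z)|\le h\}|\lesssim h^{1/2}.\tag{2.3}$$
*If moreover $s_2(\varphi)\ge c_0$, or if $\varphi$ is affine, then*
$$\int_{[0,1]^d}\min\{1,h/|\varphi(z)|\}\,dz\lesssim h\log^2(2/h).\tag{2.4}$$

**Proof:** The map $(t,z)\mapsto t(1,z)$ is injective on $[1,2]\times[0,1]^d$, with Jacobian at least one. Hence the measure in (2.3) is at most that of
$$\{Y\in\mathbb R^{d+1}\,;\ |Y|\le2\sqrt{d+1},\ |Y^{\mathrm T}SY|\le4h\}.$$
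We diagonalize $S$. Fixing all coordinates except the one attached to $s_1$ gives (2.3).

If $s_2\ge c_0$, we fix all coordinates except two. After a bounded linear change of variables, we are left with a condition $|u^2+v^2-e|\lesssim h$ or $|uv-e|\lesssim h$ on a bounded region, where $e$ is a constant. The measure is therefore $O(h\log(2/h))$.

If $\varphi$ is affine, either its gradient is bounded below or $|\varphi|$ is bounded below on the cube, and the measure is $O(h)$.

In both cases (2.4) follows by summing over the dyadic values of $|\varphi|$. ◇

### 2.1 General quadratic maps

**Proposition 2.2.** *Let $\rho\ge1$. Assume that $d^2(\theta\cdot\pi)$ has rank at least $\rho$ for all $\pi\in\mathcal P$ and all $\theta\ne0$, and let $\lambda$ be given by (1.2). Then*
$$K_j(\pi,L)\lesssim L^{\lambda j}\log^2L,\qquad1\le j\le n.$$

**Proof:** Let $W$ be the subspace represented by $w$. The ellipsoid $\{\xi\in W;\ |A_LU_\pi(z)\xi|\le1\}$ has $j$-dimensional volume equal to a constant times $|A_LU_\pi(z)w|^{-1}$. It is contained in $L^2E_z$, where
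$$E_z:=\{\xi\,;\ |\varphi_\xi(z)|\le L^{-2},\ |\nabla\varphi_\xi(z)|\le L^{-1},\ |\theta|\le1\}.$$
The integral in (2.2) is thus $\lesssim L^{2j}J$, with
$$J:=\int_{[0,1]^d}\operatorname{vol}_j(E_z\cap W)\,dz.$$
Since $U_\pi(z)^{-1}$ is bounded, there is a constant $C_1$ such that
$$|\xi|\le C_1(L^{-1}+|\theta|)\le2C_1\qquad\text{for all }\xi\in E_z.\tag{2.5}$$
We estimate $J$ in three ways.

*Step 1: the gradient.* If $\xi\in E_z$ and $|\xi|\ge2C_1/L$, then $|\theta|\gtrsim|\xi|$ by (2.5). By compactness, the linear part of the affine map $z\mapsto\nabla\varphi_\xi(z)$ then has $\rho$ singular values $\gtrsim|\xi|$. Hence for every $\xi$
$$|\{z\in[0,1]^d\,;\ \xi\in E_z\}|\lesssim\min\{1,(L|\xi|)^{-\rho}\}.$$
By Fubini's theorem,
$$J\lesssim\int_0^{2C_1}\min\{1,(Lt)^{-\rho}\}\,t^{j-1}dt\lesssim L^{-\min\{j,\rho\}}\log L.\tag{2.6}$$

*Step 2: the value, when $j\ge2$.* The map $\xi\mapsto\varphi_\xi$ is injective because $\rho\ge1$. The sum of two linearly independent symmetric matrices of rank one has rank two. Hence $W$ contains a unit vector $\xi$ with $s_2(\varphi_\xi)>0$. By compactness of $\mathcal P$ and of the Grassmannian, we can choose it with $s_2(\varphi_\xi)\gtrsim1$.

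Any line parallel to $\xi$ meets $E_z$ in a segment of length $\lesssim\min\{1,L^{-2}/|\varphi_\xi(z)|\}$. Using (2.5) and (2.4), we obtain
$$J\lesssim L^{-2}\log^2L.\tag{2.7}$$

*Step 3: the affine functions, when $j\ge m+1$.* We choose a subspace $W'\subset W\cap\{\theta=0\}$ of dimension $j-m$, and a unit vector $\xi\in W'$. Consider the intersection of $E_z$ with a translate of $W'$. The difference of two of its points belongs to $2E_z\cap\{\theta=0\}$, so its diameter is $O(1/L)$ by (2.5). Slicing parallel to $\xi$, we see that its $(j-m)$-dimensional volume is
$$\lesssim L^{-(j-m-1)}\min\{L^{-1},L^{-2}/|\varphi_\xi(z)|\}.$$
We integrate over the translates, which range over a bounded set, and then over $z$. Since $\varphi_\xi$ is affine, (2.4) gives
$$J\lesssim L^{-(j-m+1)}\log^2L.\tag{2.8}$$

*Step 4: comparison of the exponents.* Set $j_*:=m+\rho_*-1$. Then $j_*\ge\max\{\rho_*,m+1\}$ and
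$$\lambda=2-\frac{\rho_*}{j_*}=1+\frac{m-1}{j_*}.\tag{2.9}$$
If $j\le j_*$, then (2.6) and (2.7) give $L^{2j}J\lesssim L^{2j-\min\{j,\rho_*\}}\log^2L$. This is sufficient because $\min\{j,\rho_*\}\ge j\rho_*/j_*$.

If $j\ge j_*$, then (2.8) gives $L^{2j}J\lesssim L^{j+m-1}\log^2L$. This is sufficient because $j+m-1\le\lambda j$. ◇

### 2.2 Invertible quadratic forms

When $m=1$ we have $\lambda=1$. The next result gains a power of $L$ in this case.

**Proposition 2.3.** *Let $m=1$. Assume that every $\pi\in\mathcal P$ has an invertible Hessian $B$, and that either $d\ge3$, or $d=2$ and $B$ is definite. Then*
$$K_j(\pi,L)\lesssim L^{j-1/8},\qquad1\le j\le n.$$

**Proof:** Let $e_c,e_1,\dots,e_d,e_\theta$ be the canonical basis of $\mathbb R^D$. We split $\bigwedge^j\mathbb R^D$ into three orthogonal parts, with projections $P_+$, $P_-$ and $P_0$. The first is spanned by the basic wedges that contain $e_c$ but not $e_\theta$. The second is spanned by those that contain $e_\theta$ but not $e_c$, and the third by the others. The map $LA_L=\operatorname{diag}(L,1,\dots,1,L^{-1})$ acts on these parts by $L$, $L^{-1}$ and $1$. Therefore
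$$L^j|A_LU_\pi(z)w|\ge\max\{LG(z),F(z)\},\tag{2.10}$$
where $G(z):=|P_+U_\pi(z)w|$ and $F(z):=|(P_++P_0)U_\pi(z)w|$.

We have $U_\pi(z)=\exp X_z$, where $X_ze_\theta=Bz$, $X_ze_i=z_ie_c$ and $X_ze_c=0$. We extend $X_z$ to $\bigwedge^j\mathbb R^D$ as a derivation. It maps the range of $P_-$ into that of $P_0$, maps the range of $P_0$ into that of $P_+$, and vanishes on the range of $P_+$. Hence
$$P_-U_\pi(z)w=P_-w,\qquad P_0U_\pi(z)w=P_0w+X_zP_-w,$$
and $P_+U_\pi(z)w$ is a polynomial of degree at most two in $z$.

*Step 1: the sublevel sets of $F$.* We claim that
$$|\{z\in[0,1]^d\,;\ F(z)\le h\}|\lesssim h^2\qquad\text{for all }h>0.\tag{2.11}$$
Since $|U_\pi(z)w|\gtrsim1$, the function $F$ is bounded below when $|P_-w|$ is small. We may thus assume that $|P_-w|\gtrsim1$.

We write $P_-w=e_\theta\wedge\omega$ with $\omega\in\bigwedge^{j-1}\mathbb R^d$. The vector $\omega$ is obtained from $w$ by a contraction and a projection, so it is decomposable. Let $H\subset\mathbb R^d$ be the subspace that it represents. Denoting by $\iota_z$ the contraction with $z$, we have
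$$X_zP_-w=Bz\wedge\omega+e_\theta\wedge e_c\wedge\iota_z\omega.$$
The kernel of $z\mapsto X_zP_-w$ is therefore $\{z;\ Bz\in H,\ z\perp H\}$. This subspace is totally isotropic for $B$. Its dimension is at most $d/2$, and it is trivial if $B$ is definite.

Under our hypotheses the map $z\mapsto X_zP_-w$ thus has rank at least two. By compactness it has two singular values $\gtrsim1$. Since $F(z)\ge|P_0w+X_zP_-w|$, this proves (2.11).

*Step 2: $G$ does not vanish identically.* Let $W$ be the subspace represented by $w$. We have $G(z)\ne0$ whenever $U_\pi(z)W$ does not contain $e_\theta$ and is not contained in $\{c=0\}$. Indeed, forgetting the coordinate $\theta$ then sends $U_\pi(z)w$ to a $j$-vector that does not belong to $\bigwedge^j\mathbb R^d$.

The second condition holds for almost every $z$, because $\varphi_\xi\neq0$ for any nonzero $\xi\in W$. The first one fails only when
$$U_\pi(-z)e_\theta=(\pi(z),-Bz,1)$$
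belongs to $W$. The components of this vector are linearly independent polynomials in $z$, and $W\ne\mathbb R^D$. Hence this happens only on a null set.

*Step 3: conclusion.* By Step 2 and compactness, some component of $P_+U_\pi(z)w$ is a polynomial of degree at most two with norm $\gtrsim1$. By (2.3), the set $Z:=\{z\in[0,1]^d;\ G(z)\le L^{-1/2}\}$ has measure $\lesssim L^{-1/4}$. From (2.11) we get
$$\int_Z\frac{dz}{F(z)}\lesssim\int_0^\infty\min\{|Z|,t^{-2}\}\,dt\lesssim|Z|^{1/2}\lesssim L^{-1/8}.$$
Outside $Z$ we have $LG\ge L^{1/2}$. The result now follows from (2.10). ◇

## 3. From quadratic maps to $C^2$ maps

In this section $f$ is 2-nondegenerate. The set $\mathcal P$ consists of the Taylor polynomials $\pi_x(z):=\frac12d^2f(x)[z,z]$, for $x\in\overline{I_0}$.

### 3.1 The cells and their lattices

We fix an integer $L\ge2$, to be chosen later. We divide $I_0$ into $L^d$ equal half-open cubes, its children, and we repeat this operation. The partition obtained after $k$ steps is denoted by $\mathcal T_k$, and the side of its cells by $r_k$.

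To a cell $I=x_I+r[0,1)^d$ we associate the rescaled map
$$f_I(y):=r^{-2}\big(f(x_I+ry)-f(x_I)-r\,df(x_I)y\big),\qquad y\in[0,1]^d.$$
The maps $f_I$ are bounded in $C^1$. Since $d^2f$ is uniformly continuous, $f_I-\pi_{x_I}$ tends to zero in $C^1$ as $r\to0$, uniformly in $I$.

We also associate to $I$ the lattice $\Lambda_I\subset\mathbb R^D$ formed by the vectors
$$\big(\psi(x_I),\ r\nabla\psi(x_I),\ r^2\theta\big),\qquad\text{where }\psi(x)=c+p\cdot x+\theta\cdot f(x),\quad(c,p,\theta)\in\mathbb Z^D.\tag{3.1}$$
Its covolume is $r^{d+2m}$.

Let $I'$ be the child of $I$ with corner $x_I+ry$. The identity
$$\psi(x_I+ry)=\psi(x_I)+r\nabla\psi(x_I)\cdot y+r^2\theta\cdot f_I(y)$$
and its derivative in $y$ show that
$$\Lambda_{I'}=M_{I'}\Lambda_I,\qquad M_{I'}:=A_LU_{f_I}(y).\tag{3.2}$$
We denote by $\operatorname{Avg}_{I'}$ the average over the children of $I$.

### 3.2 A perturbation result

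**Lemma 3.1.** *There is a constant $C_0$, independent of $L$, with the following property. For every $L$ there is $k_0$ such that, for all $k\ge k_0$, all $I\in\mathcal T_k$ and all decomposable $w\ne0$ in $\bigwedge^j\mathbb R^D$, $1\le j\le n$,*
$$\operatorname{Avg}_{I'}\frac1{|M_{I'}w|}\le C_0\,\frac{K_j(\pi_{x_I},L)}{|w|}.$$

**Proof:** We write $\pi:=\pi_{x_I}$ and $e:=f_I-\pi$. We choose $k_0$ so that $|e|$ and $|de|$ are at most $L^{-2}$ on $[0,1]^d$ for all $k\ge k_0$.

Let $I'$ be the child with corner $x_I+ry$, and let $z\in y+[0,1/L)^d$. By (2.1),
$$M_{I'}=R\;U_\pi(L(y-z))\;A_LU_\pi(z),$$
where
$$R\xi:=\big(c+L^2\theta\cdot e(y),\ p+L\nabla(\theta\cdot e)(y),\ \theta\big).$$
The maps $R$ and $U_\pi(L(y-z))$, and their inverses, are bounded independently of $L$. Hence
$$|M_{I'}w|^{-1}\le C_0|A_LU_\pi(z)w|^{-1}.$$
We conclude by integrating in $z$ and summing over the children. ◇

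### 3.3 The average degeneracy

Let $|\Delta|$ denote the covolume of a discrete subgroup $\Delta$ in its linear span, with $|\{0\}|=1$. Following [11], we measure the degeneracy of a lattice $\Lambda$ by
$$\alpha_j(\Lambda):=\max\{|\Delta|^{-1}\,;\ \Delta\subset\Lambda\text{ of rank }j\},\qquad0\le j\le D.$$
The maximum is attained at a primitive sublattice. We use the classical inequality
$$|\Delta\cap\Delta'|\,|\Delta+\Delta'|\le|\Delta|\,|\Delta'|\tag{3.3}$$
for primitive sublattices, where $\Delta+\Delta'$ is the primitive sublattice that they span. See [11, Lemma 5.6].

**Proposition 3.2.** *For every $\varepsilon>0$ there exist $L$ and $C$ such that, for all $k\ge0$ and $1\le j\le D$,*
$$\frac1{\#\mathcal T_k}\sum_{I\in\mathcal T_k}\alpha_j(\Lambda_I)\le C\,r_k^{-\lambda j-\varepsilon}.\tag{3.4}$$
*Under the hypotheses of Theorem 1.2, this also holds with $\varepsilon=0$.*

**Proof:** We first keep $L$ fixed, and we increase $k_0$ so that $r_{k_0}\le1$. By (3.2) there is $A=A(L)\ge1$ which bounds the norms of all the maps $M_{I'}^{\pm1}$ on all exterior powers.

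*Step 1: one rank.* Let $I\in\mathcal T_k$ with $k\ge k_0$, let $1\le j\le n$, and write $\alpha_i:=\alpha_i(\Lambda_I)$. We claim that
$$\operatorname{Avg}_{I'}\alpha_j(\Lambda_{I'})\le C_0K_j(\pi_{x_I},L)\,\alpha_j+A^2\max_{1\le i\le\min\{j,D-j\}}\sqrt{\alpha_{j-i}\,\alpha_{j+i}}.\tag{3.5}$$
Let $\Delta_0$ be a primitive sublattice which realizes $\alpha_j$. We distinguish two cases.

- Every other primitive sublattice $\Delta$ of rank $j$ satisfies $|\Delta|>A^2|\Delta_0|$. Then $M_{I'}\Delta_0$ realizes $\alpha_j(\Lambda_{I'})$ for every child, and Lemma 3.1 gives (3.5).
- Some primitive $\Delta\ne\Delta_0$ of rank $j$ satisfies $|\Delta|\le A^2|\Delta_0|$. Then $\Delta+\Delta_0$ has rank $j+i$ with $i\ge1$, and (3.3) gives $\alpha_j^2\le A^2\alpha_{j-i}\alpha_{j+i}$. Since $\alpha_j(\Lambda_{I'})\le A\alpha_j$, we obtain (3.5) again.

*Step 2: all ranks together.* For a cell $I$ of side $r\le1$, we set $\beta_j(I):=r^{\lambda j}\alpha_j(\Lambda_I)$. Then $\beta_0=1$. Since $D\ge j_*$, (2.9) gives $\lambda D\ge D+m-1=d+2m$, and therefore $\beta_D\le1$.

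With $t:=1/(4nA^2)$, we define
$$\sigma(I):=\sum_{j=1}^nt^{j(D-j)}\beta_j(I).$$
The exponent $j(D-j)$ exceeds the mean of its values at $j-i$ and $j+i$ by $i^2\ge1$. Hence
$$t^{j(D-j)}\sqrt{\beta_{j-i}(I)\,\beta_{j+i}(I)}\le t\,(\sigma(I)+1).$$
We multiply (3.5) by $t^{j(D-j)}(r/L)^{\lambda j}$ and sum over $j$. This yields
$$\operatorname{Avg}_{I'}\sigma(I')\le\Big(\gamma(L)+\frac14\Big)\sigma(I)+\frac14,\tag{3.6}$$
where
$$\gamma(L):=C_0\max_{1\le j\le n}\,\sup_{\pi\in\mathcal P}\,L^{-\lambda j}K_j(\pi,L).$$

*Step 3: iteration.* Let $\bar\sigma_k$ be the average of $\sigma$ over $\mathcal T_k$. By Proposition 2.2, $\gamma(L)\lesssim\log^2L$ with a constant independent of $L$. We can thus choose $L$ such that $\gamma(L)+2\le L^\varepsilon$. Then (3.6) gives
$$\bar\sigma_{k+1}+1\le L^\varepsilon(\bar\sigma_k+1)\qquad\text{for }k\ge k_0,$$
so that $\bar\sigma_k\lesssim r_k^{-\varepsilon}$.

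Under the hypotheses of Theorem 1.2, Proposition 2.3 allows us to choose $L$ with $\gamma(L)\le1/4$. Then $\bar\sigma_{k+1}\le\bar\sigma_k/2+1/4$, and $\bar\sigma_k$ is bounded.

Together with $\beta_D\le1$, this proves (3.4) for $k\ge k_0$. The finitely many earlier generations are absorbed in the constant. ◇

## 4. Proof of the counting estimates

### 4.1 A local error estimate

The following lemma is a standard form of the Lipschitz principle, see for instance [27]. We include its short proof.

**Lemma 4.1.** *Let $\Omega\subset\mathbb R^D$ be contained in the ball of radius $C_2$ centred at the origin. Assume that, for every $0<h\le1$, its boundary can be covered by $C_2h^{1-D}$ balls of radius $h$. Then for every lattice $\Gamma$, with dual lattice $\Gamma^*$, and every $Q>0$,*
$$\left|\#(Q\Omega\cap\Gamma)-\frac{Q^D|\Omega|}{|\Gamma|}\right|\le C\,\frac{Q^D}{|\Gamma|}\sum_{j=1}^D\frac{\alpha_j(\Gamma^*)}{Q^j},$$
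*where $C$ depends only on $C_2$ and $D$.*

**Proof:** Let $\mu_1\le\dots\le\mu_D$ and $\mu_1^*\le\dots\le\mu_D^*$ be the successive minima of $\Gamma$ and $\Gamma^*$. We use the following facts from the geometry of numbers [7, 6], with constants depending only on $D$:

- $|\Gamma|$ is comparable to $\mu_1\cdots\mu_D$;
- $\mu_i^*\mu_{D+1-i}\lesssim1$;
- the Voronoi cell of $\Gamma$ has diameter $\lesssim\mu_D$;
- the centred ball of radius $s$ contains $\lesssim\prod_i(1+s/\mu_i)$ points of $\Gamma$.

The second fact and Hadamard's inequality give
$$\mu_{D-j+1}\cdots\mu_D\lesssim(\mu_1^*\cdots\mu_j^*)^{-1}\le\alpha_j(\Gamma^*).\tag{4.1}$$

Assume first that $\mu_D\le Q$. The union of the Voronoi cells of the points of $Q\Omega\cap\Gamma$ differs from $Q\Omega$ only within distance $O(\mu_D)$ of $\partial(Q\Omega)$. This region has volume $\lesssim Q^{D-1}\mu_D$, and we conclude by (4.1) with $j=1$.

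Otherwise, let $j\ge1$ be the number of minima larger than $Q$. Both terms on the left-hand side are then
$$\lesssim\frac{Q^{D-j}}{\mu_1\cdots\mu_{D-j}}\lesssim\frac{Q^D}{|\Gamma|}\,\frac{\mu_{D-j+1}\cdots\mu_D}{Q^j},$$
and we conclude again by (4.1). ◇

### 4.2 Proof of Theorems 1.1 and 1.2

We fix $L$ as in Proposition 3.2, with $\varepsilon=0$ in the case of Theorem 1.2. The implicit constants may now depend on $L$, but not on $Q$ or $\delta$.

Let $k$ be the first generation such that $r:=r_k$ satisfies $r^2\le\delta/Q$. Then $\eta:=\delta/(Qr^2)$ satisfies $1\le\eta\lesssim1$.

For $I\in\mathcal T_k$, let $\Omega_I$ be the set of real triples $(q,a,b)$ such that
$$0<q\le Q,\qquad a/q\in I,\qquad\|qf(a/q)-b\|_*<\delta.$$
We have $N(Q,\delta)=\sum_I\#(\Omega_I\cap\mathbb Z^D)$ and $V(Q,\delta)=\sum_I|\Omega_I|$.

Each set $\Omega_I$ is made isotropic by the linear map
$$T_I(q,a,b):=\left(q,\ \frac{a-qx_I}r,\ \frac{b-qf(x_I)-df(x_I)(a-qx_I)}{r^2}\right).$$
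Indeed $T_I\Omega_I=Q\Omega_I'$, where $\Omega_I'$ is the image of the convex set
$$\Sigma:=(0,1]\times[0,1)^d\times\{u\in\mathbb R^m;\ \|u\|_*<\eta\}$$
under the map
$$\Psi_I(s,y,u):=(s,\ sy,\ sf_I(y)+u).$$
The maps $\Psi_I$ are uniformly bounded and uniformly Lipschitz on $\overline\Sigma$. They send the interior of $\Sigma$ onto an open set, so $\partial\Omega_I'\subset\Psi_I(\partial\Sigma)$. The sets $\Omega_I'$ therefore satisfy the hypotheses of Lemma 4.1 with a common constant.

The lattice $\Gamma_I:=T_I\mathbb Z^D$ has covolume $r^{-d-2m}$. If $(q,a',b')=T_I(q,a,b)$ and $\psi$ is as in (3.1), then
$$cq+p\cdot a+\theta\cdot b=\psi(x_I)\,q+r\nabla\psi(x_I)\cdot a'+r^2\theta\cdot b'.$$
This shows that $\Gamma_I^*=\Lambda_I$.

We apply Lemma 4.1 to each of the $O(r^{-d})$ cells, and we sum using Proposition 3.2:
$$|N(Q,\delta)-V(Q,\delta)|\lesssim Q^Dr^{2m}\,r^{-\varepsilon}\sum_{j=1}^D\big(Q^{-1}r^{-\lambda}\big)^j.$$
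It remains to bound the three factors. We have
$$Q^Dr^{2m}\le\delta^mQ^{d+1}\lesssim V(Q,\delta),\qquad r^{-1}\lesssim(Q/\delta)^{1/2}\le Q,$$
and
$$Q^{-1}r^{-\lambda}\lesssim Q^{-1}(Q/\delta)^{\frac1{1+\kappa}}=(\delta Q^\kappa)^{-\frac1{1+\kappa}}\le1.$$
This proves Theorem 1.1. Since $\kappa=1$ when $m=1$, it also proves Theorem 1.2. ◇

### 4.3 Proof of Corollary 1.3

For the first point we may assume that $\varepsilon\le1$. Since $N$ increases with $\delta$, we replace $\delta$ by $\max\{\delta,Q^{-(1-\varepsilon)/m}\}$ and apply Theorem 1.1 with a sufficiently small exponent in place of $\varepsilon$. In the setting of Theorem 1.2 we use $\max\{\delta,Q^{-1}\}$ instead.

For the second point, we cut $I_0$ into finitely many cubes, on the closure of each of which one component $f_i$ has a nowhere vanishing Hessian. A rational point of $\mathcal M$ is determined by its projection on the graph of $f_i$. The first point, with $m=1$ and $\delta=1/Q$, bounds the number of these projections.

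For the third point, Beresnevich, Lee, Vaughan and Velani [3] proved that
$$\dim(\mathcal M\cap\mathcal S(\tau))\ge\frac{n+1}{\tau+1}-m$$
for every $C^2$ submanifold of codimension $m$ and every $1/n\le\tau<1/m$.

Conversely, let $(x,f(x))\in\mathcal M\cap\mathcal S(\tau)$. For infinitely many powers of two $Q$, there is an integer triple $(q,a,b)$ such that
$$Q/2<q\le Q,\qquad a/q\in I_0,\qquad|x-a/q|\lesssim Q^{-1-\tau},\qquad\|qf(a/q)-b\|_*\lesssim Q^{-\tau}.$$
Since $m\tau<1$, the first point shows that there are $O(Q^{d+1-m\tau})$ such triples for each $Q$. The Hausdorff–Cantelli lemma then bounds the dimension by
$$\frac{d+1-m\tau}{1+\tau}=\frac{n+1}{\tau+1}-m.\qquad◇$$

### 4.4 Proof of Proposition 1.4

We take $I_0=[0,1)^d$ and the sup norm on $\mathbb R^m$.

1. Let $d\ge m$ and $f(x)=(x_1^2,x_1x_2,\dots,x_1x_m)$. This map is 2-nondegenerate and vanishes on $\{x_1=0\}$. Hence $N(Q,\delta)\gtrsim Q^d$ for every $\delta$, while $V(Q,\delta)=o(Q^d)$ when $\delta=o(Q^{-1/m})$.

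2. Let $d\ge m-1$ and $f(x)=x_1^2\,(1,x_1,\dots,x_{m-1})$. Its components have degree at most three and are linearly independent modulo affine functions, so $f$ is 3-nondegenerate. Every pair $(q,a)$ with $a/q\in I_0$ and $a_1<\sqrt{\delta q}$ is counted, with $b=0$. Hence $N(Q,\delta)\gtrsim\delta^{1/2}Q^{d+1/2}$, and $N/V\to\infty$ when $\delta=o(Q^{-1/(2m-1)})$. This contradicts (1.1) because $2m-1>m$.

3. Let $\delta=\sqrt{\log Q}/Q$, so that $V(Q,\delta)$ is of order $Q^d\sqrt{\log Q}$. For $f=x^2$ and $Q$ large, every solution of $a^2\equiv1\pmod q$ with $Q/2<q\le Q$ is counted. There are at least $2^{\nu(q)-1}$ of them for each $q$, where $\nu(q)$ is the number of distinct prime factors of $q$. For $f=x_1x_2$, every pair with $q\mid a_1a_2$ is counted, and there are $\sum_{0\le a<q}\gcd(a,q)$ of them for each $q$. The classical mean values
$$\sum_{q\le Q}2^{\nu(q)}\sim\frac{Q\log Q}{\zeta(2)},\qquad\sum_{q\le Q}\ \sum_{0\le a<q}\gcd(a,q)\sim\frac{Q^2\log Q}{2\zeta(2)}$$
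give $N(Q,\delta)\gtrsim Q^d\log Q$ in both cases. ◇

## 5. Conclusion and perspectives

The volume predicts the number of rational points near every 2-nondegenerate $C^2$ manifold, in the whole range conjectured by Huang. The manifold enters the proof only through the shape function (2.2) of its Taylor polynomials and the continuity of its second derivatives.

Two questions remain open here. The first is the correct range of $\delta$ for $l$-nondegenerate manifolds with $l\ge3$, whose Taylor polynomials of degree two no longer carry enough information. The second is whether the exponent $\kappa$ is optimal when $\rho\ge3$ and $m\ge2$. It is not when $\rho=d$, in view of [24, 12].

## References

[1] V. Beresnevich, Rational points near manifolds and metric Diophantine approximation, *Ann. of Math.* 175 (2012).

[2] V. Beresnevich, D. Dickinson, S. Velani, Diophantine approximation on planar curves and the distribution of rational points, *Ann. of Math.* 166 (2007).

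[3] V. Beresnevich, L. Lee, R. C. Vaughan, S. Velani, Diophantine approximation on manifolds and lower bounds for Hausdorff dimension, *Mathematika* 63 (2017).

[4] V. Beresnevich, R. C. Vaughan, S. Velani, E. Zorin, Diophantine approximation on manifolds and the distribution of rational points: contributions to the convergence theory, *Int. Math. Res. Not.* (2017).

[5] V. Beresnevich, L. Yang, Khintchine's theorem and Diophantine approximation on manifolds, *Acta Math.* 231 (2023).

[6] U. Betke, M. Henk, J. M. Wills, Successive-minima-type inequalities, *Discrete Comput. Geom.* 9 (1993).

[7] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

[8] M. Chen, A. Seeger, R. Srivastava, N. Technau, preprint on rational points near space curves.

[9] A. Cohen, J.-M. Mirebeau, Greedy bisection generates optimally adapted triangulations, *Math. Comp.* 81 (2012).

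[10] N. Elkies, Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction, *ANTS IV*, Springer, 2000.

[11] A. Eskin, G. Margulis, S. Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, *Ann. of Math.* 147 (1998).

[12] J. Hickman, R. Srivastava, J. Wright, Counting rational points near manifolds: a refined estimate, a conjecture and a variant, preprint.

[13] J.-J. Huang, Rational points near planar curves and Diophantine approximation, *Adv. Math.* 274 (2015).

[14] J.-J. Huang, The density of rational points near hypersurfaces, *Duke Math. J.* 169 (2020).

[15] J.-J. Huang, Extremal affine subspaces and Khintchine–Jarník type theorems, *Geom. Funct. Anal.* 34 (2024).

[16] M. N. Huxley, The rational points close to a curve, *Ann. Scuola Norm. Sup. Pisa* 21 (1994).

[17] O. Khalil, Bounded and divergent trajectories and expanding curves on homogeneous spaces, *Trans. Amer. Math. Soc.* 373 (2020).

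[18] J.-M. Mirebeau, *Approximation adaptative et anisotrope par éléments finis : théorie et algorithmes*, PhD thesis, 2010 (arXiv, January 2011).

[19] F. Munkelt, On the number of rational points close to a compact manifold under a less restrictive curvature condition, preprint, 2022.

[20] D. Schindler, R. Srivastava, N. Technau, Rational points near manifolds, homogeneous dynamics, and oscillatory integrals, preprint, 2023.

[21] D. Schindler, S. Yamagishi, Density of rational points near/on compact manifolds with certain curvature conditions, *Adv. Math.* 403 (2022).

[22] D. Simmons, Some manifolds of Khinchin type for convergence, *J. Théor. Nombres Bordeaux* 30 (2018).

[23] A. Smith, Lattice points in thickened parabolas and rational points near hypersurfaces, preprint.

[24] R. Srivastava, Counting rational points in non-isotropic neighborhoods of manifolds, preprint, 2024.

[25] R. Srivastava, N. Technau, Density of rational points near flat/rough hypersurfaces, preprint, 2023.

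[26] R. C. Vaughan, S. Velani, Diophantine approximation on planar curves: the convergence theory, *Invent. Math.* 166 (2006).

[27] M. Widmer, Counting primitive points of bounded height, *Trans. Amer. Math. Soc.* 362 (2010).
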